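\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
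\newcommand{\ud}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}

\title[Triple product $L$-values over arbitrary sets]{On Non-vanishing of Triple Product $L$-values over Arbitrary Sets of Newforms: Prime Level Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any three sets of at least $p^{1-\delta}$ newforms of weight two and large prime level $p$ contain a triple with non-zero central triple product $L$-value, provided the root number is $+1$. This follows from an asymptotic formula, with a power saving, for trilinear forms in the central values with arbitrary bounded coefficients. The main input is a rigidity property of the lattices of isogenies between supersingular elliptic curves.
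\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Non-vanishing via the Gross--Kudla Formula}

The central value of a triple product $L$-function decides whether three automorphic representations have a non-zero trilinear period \cite{HK91}. To ask when it vanishes is the automorphic counterpart of asking which irreducible representations occur in a tensor product.

Let $p$ be a prime and let $\cF$ be the set of normalized Hecke eigenforms in $S_2(\Gamma_0(p))$, so that $|\cF| = p/12+O(1)$. We write the $n$-th Fourier coefficient of $f \in \cF$ as $\lambda_f(n)\sqrt{n}$, and put $\eta_f := \lambda_f(p)\sqrt{p} \in \{\pm 1\}$. For $f,g,h \in \cF$ the $L$-function $L(s,f\times g\times h)$ has degree $8$, conductor $p^5$ and root number $\eta_f\eta_g\eta_h$. One expects its central value to be non-zero for almost all triples of root number $+1$.

Feigon--Whitehouse \cite{FW10} obtained exact formulae for averages of these central values and deduced non-vanishing results. Guan \cite{Gu21} extended their work to other weights and levels. In such arguments the forms being summed run through a complete eigenbasis, so that orthogonality or a trace formula applies. This leaves open a simple consequence of the above expectation: if $f,g,h$ are confined to three \emph{given} sets, of density $1/100$ say, can one still find a non-zero central value? Our central result answers this question, even for polynomially sparse sets.

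\begin{theorem} \label{thm: NV}
Let $p$ be a sufficiently large prime. Let $\cF_1,\cF_2,\cF_3$ be any subsets of $\cF$ such that $\eta_f\eta_g\eta_h=1$ on $\cF_1\times\cF_2\times\cF_3$ and
$$ |\cF_1|\,|\cF_2|\,|\cF_3| \geq p^{3-\frac{1}{4000}}. $$
Then $L(\tfrac12,f\times g\times h)\neq 0$ for some $(f,g,h) \in \cF_1\times\cF_2\times\cF_3$.
\end{theorem}

The statement is analogous to Gowers's theorem that a quasirandom group has no large product-free triple of sets \cite{Go08}. We deduce it from the evaluation of the first moment with arbitrary weights on the three forms. Put
$$ \cL(f,g,h) := \frac{\zeta(2)^2 L(\frac12,f\times g\times h)}{L(1,\sym^2 f)L(1,\sym^2 g)L(1,\sym^2 h)}, $$
where the $L$-functions include all finite Euler factors. Let $\psi(m) := m\prod_{\ell \mid m}(1+\ell^{-1})$. For $p \nmid m$ we introduce the multiplicative functions
\begin{equation} \label{eq: OmegaDef}
\omega_f(m) := \frac{\sqrt{m}}{\psi(m)}\sum_{d^2\mid m}\frac{\mu(d)}{d}\lambda_f\Big(\frac{m}{d^2}\Big), \qquad \nu(m)=\nu_{f,g,h}(m) := \psi(m)\,\omega_f(m)\omega_g(m)\omega_h(m).
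\end{equation}
The function $j \mapsto \omega_f(\ell^j)$ is the spherical function of $f$ at the prime $\ell \neq p$. The unramified trilinear integral \cite[Lemma 2.2]{Ic08} reads
\begin{equation} \label{eq: Ichino}
\sum_{j\geq 0}\nu(\ell^j) = \frac{\zeta_{\ell}(2)^2 L_{\ell}(\frac12,f\times g\times h)}{L_{\ell}(1,\sym^2 f)L_{\ell}(1,\sym^2 g)L_{\ell}(1,\sym^2 h)},
\end{equation}
and is valid for any values of $\lambda_f(\ell),\lambda_g(\ell),\lambda_h(\ell)$ in $[-2,2]$. Thus $\sum_m \nu(m)$ is formally the Euler product of $\cL(f,g,h)$ away from $p$. The next theorem says that, against product weights, a very short piece of this series replaces the central value.

\begin{theorem} \label{thm: Tri}
Let $1\leq Y\leq \sqrt{p}$. Let $\theta:\Z_{\geq 1}\to[0,1]$ satisfy $\theta(m)=1$ for $m\leq Y$ and $\theta(m)=0$ for $m>\sqrt{p}$. For all complex numbers $a_f,b_g,c_h$ of modulus at most $1$ and any $\epsilon>0$ we have
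$$ \sum_{f,g,h\in\cF}a_fb_gc_h\Big\{\cL(f,g,h)-(1+\eta_f\eta_g\eta_h)\sum_m\theta(m)\nu_{f,g,h}(m)\Big\} \ll_{\epsilon} p^{3+\epsilon}\big(p^{-\frac{1}{936}}+Y^{-\frac12}\big). $$
\end{theorem}

The trivial bound for $\sum a_fb_gc_h\cL(f,g,h)$ is $O(p^3)$. To our knowledge no asymptotic formula with an error term $o(p^3)$ was available for general weights.

We reach the central values through a period formula. Let $\cX$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\mathbb{F}}_p$, equipped with Eichler's measure of total mass $V:=(p-1)/12$. Each $f\in\cF$ corresponds to a real Hecke eigenfunction $\phi_f$ on $\cX$ of norm one (see \S\ref{sec: Notation}).

\begin{theorem}[Gross--Kudla] \label{thm: GK}
For $f,g,h\in\cF$ we have
$$ \cL(f,g,h)=\Big(\frac{p}{12}\Big)^2\Big(\int_{\cX}\phi_f(x)\phi_g(x)\phi_h(x)\,\ud x\Big)^2. $$
\end{theorem}

\begin{remark}
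This is \cite[Corollary 11.3]{GK92} (see also \cite{BS96, FW10}), with the Petersson norm rewritten by $8\pi^3\langle f,f\rangle=pL(1,\sym^2f)$. Both sides vanish when the root number is $-1$.
\end{remark}

\subsection{Main Geometric Results}

To a real sequence $a=(a_f)$ with $|a_f|\leq 1$ we attach
$$ M_a(x,y):=\sum_{f\in\cF}a_f\phi_f(x)\phi_f(y), \qquad \widehat{a}(m):=\sum_{f\in\cF}a_f\omega_f(m). $$
Opening the square in Theorem \ref{thm: GK} turns the trilinear form into a cubic moment over pairs of curves:
\begin{equation} \label{eq: Cubic}
\sum_{f,g,h}a_fb_gc_h\cL(f,g,h)=\Big(\frac{p}{12}\Big)^2\iint_{\cX^2}M_a(x,y)M_b(x,y)M_c(x,y)\,\ud x\,\ud y.
\end{equation}
Write $E_x$ for a curve in the class $x$, and $\bar{x}$ for the class of its Frobenius twist. Let $C_m(x,y)$ be the number of isogenies $E_x\to E_y$ with cyclic kernel of order $m$, counted up to sign.

\begin{definition} \label{def: Close}
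Put $m_0:=p^{1/28}$. A pair $(x,y)\in\cX^2$ is \emph{close} if there is an isogeny of degree at most $m_0$ from $E_x$ to $E_y$ or to $E_{\bar{y}}$. Otherwise it is \emph{distant}.
\end{definition}

Our first geometric result says that on most close pairs $M_a$ essentially depends only on the degree of the isogeny.

\begin{theorem} \label{thm: Close}
For $m\leq m_0$ we have
$$ \iint_{\cX^2}C_m(x,y)\,\big|M_a(x,y)-V^{-1}\widehat{a}(m)\big|\,\ud x\,\ud y\ll_{\epsilon} m\,p^{\frac56+\epsilon}. $$
\end{theorem}

The distant pairs can carry almost all of $\iint M_a^2$. Our second geometric result, which is the main one, says that they never carry the cubic moment.

\begin{theorem} \label{thm: Distant}
We have
$$ \iint_{(x,y)\ \mathrm{distant}}|M_a(x,y)|^3\,\ud x\,\ud y\ll_{\epsilon}p^{1-\frac{1}{936}+\epsilon}. $$
\end{theorem}

\subsection{Main Steps}

Suppose that $M_a$ is large at the pairs $(x,\pi(x))$, for some injective map $\pi$ defined on a large part of $\cX$. Since $M_a$ commutes with the Hecke operators, $\pi$ must then preserve the existence of an isogeny of degree $n$ for many pairs of curves and many $n$ (Proposition \ref{prop: Amp}). We take $n$ slightly larger than $\sqrt{p}$. The lattices $\Hom(E_{x'},E_x)$ and $\Hom(E_{\pi(x')},E_{\pi(x)})$ then represent many common integers.

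If the coefficients of the second degree form satisfy no small linear relation, the two lattices must have isometric sublattices of small index (Lemma \ref{lem: Rigid}). This forces $\pi(x)$ to be close to $x$ or to $x'$ (Lemma \ref{lem: Orders}). Small relations are rare, by the Ramanujan bound for forms of weights $2$, $4$ and $6$ (Proposition \ref{prop: Generic}). Theorem \ref{thm: Distant} follows.

Theorem \ref{thm: Tri} results from \eqref{eq: Cubic} and the two geometric theorems. Its main term is not visibly positive on arbitrary sets, so Theorem \ref{thm: NV} needs one more step. We remove the primes below $(\log p)^3$ by a mollifier, and show that a set of $p^{1-\delta}$ forms cannot be strongly biased at the remaining primes.

\subsection{Discussion on Methods}

\subsubsection{Range of the Large Sieve}

The approximate functional equation for $L(\frac12,f\times g\times h)$ has length $p^{5/2}$. The spectral large sieve bounds the contribution of the square-free $n\asymp X$ to the trilinear form by $p^{\epsilon}(p^3X^{-1/2}+p^2X^{1/2})$. This saves a power only for $X\leq p^{2-\epsilon}$, and at the full length it is worse than the trivial bound. Theorem \ref{thm: Distant} takes the place of an estimate in the missing range.

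\subsubsection{Sources of the Ideas}

Bounding diagonal matrix coefficients by averaging an operator with Hecke operators is a method of quantum ergodicity, see Anantharaman--Le Masson \cite{AL15} and Brooks--Le Masson--Lindenstrauss \cite{BLL16}. We use many primes at once, as in the amplification of Iwaniec--Sarnak \cite{IS95}. Lemma \ref{lem: Rigid} is a quantitative relative of Wolpert's theorem that a generic flat torus is determined by its spectrum \cite{Wo78}. The use of a spectral gap to rule out concentration on special subvarieties is in the spirit of Einsiedler--Margulis--Venkatesh \cite{EMV09}. Exact automorphisms of supersingular isogeny graphs were studied by Mayo \cite{Ma23}, while we need to control maps preserving only a small proportion of the isogenies. In \S\ref{sec: Central} the mollifier imitates a short Euler product, as in Radziwi{\l}{\l}--Soundararajan \cite{RS15}, and Bonami's inequality \cite{Bo70} is applied to small sets as in Kahn--Kalai--Linial \cite{KKL88}.

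\subsubsection{Limitations}

The exponents are small and we have not optimized them. We treat only weight two and prime level. We do not prove that a positive proportion of the central values are non-zero.

\section{Preliminaries}

\subsection{Notation and Convention} \label{sec: Notation}

We assume throughout that $p$ is large. The letter $\ell$ denotes a prime, and $\tau$ is the divisor function. Implied constants depend at most on $\epsilon$, whose value may change from line to line. The facts recalled in the next two paragraphs can be found in \cite[\S\S 1, 2, 5]{Gr87} and \cite[Chapters 41, 42]{Vo21}.

\subsubsection{Supersingular Curves and Hecke Operators}

For $x\in\cX$ put $w_x:=|\mathrm{Aut}(E_x)|/2\in\{1,2,3\}$. The measure on $\cX$ gives $x$ the mass $1/w_x$, and its total mass is $V$. Hence sums and integrals of non-negative functions agree up to bounded factors. We identify a kernel $P$ on $\cX^2$ with the operator $P\phi(x)=\int P(x,y)\phi(y)\,\ud y$ on $\mathrm{L}^2(\cX)$, whose norm we denote by $\|P\|$. Then $\tr P=\int P(x,x)\,\ud x$ and $\|P\|_{\HS}^2=\iint|P|^2$.

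Let $T_n(x,y)$ be the number of isogenies $E_x\to E_y$ of degree $n$, up to sign. The kernels $T_n$ and $C_n$ are symmetric. We have $T_p\phi(x)=\phi(\bar{x})$ and $T_{np}=T_nT_p$. For $p\nmid n$ we have
$$ T_n=\sum_{d^2\mid n}C_{n/d^2}, \qquad C_n\phi(x)=\sum_{D}\phi(E_x/D), $$
where $D$ runs through the $\psi(n)$ cyclic subgroups of order $n$ of $E_x$. By Eichler's theorem, the constant $V^{-1/2}$ and the real functions $\phi_f$, $f\in\cF$, form an orthonormal basis of $\mathrm{L}^2(\cX)$ with $T_n\phi_f=\lambda_f(n)\sqrt{n}\,\phi_f$. Consequently
\begin{equation} \label{eq: Eigen}
C_m\phi_f=\psi(m)\omega_f(m)\phi_f, \qquad \phi_f(\bar{x})=\eta_f\phi_f(x).
\end{equation}
Bessel's inequality gives $\sum_f\phi_f(x)^2\leq w_x$. Hence for every $x$
\begin{equation} \label{eq: Row}
\sum_{y\in\cX}M_a(x,y)^2\leq 9, \qquad \text{and in particular}\quad |M_a(x,y)|\leq 3.
\end{equation}

We have $C_mC_n=C_{mn}$ for coprime $m,n$, and the $C_{\ell^j}$ satisfy the same relations as the distance operators of the $(\ell+1)$-regular tree. For example $C_{\ell}^2=C_{\ell^2}+(\ell+1)$. Therefore, for $p\nmid mn$, there are integers $\gamma_k\geq 0$ with
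\begin{equation} \label{eq: HeckeRel}
C_mC_n=\sum_{k\mid mn}\gamma_kC_k, \qquad \gamma_1=\psi(m)\id_{m=n}, \qquad \sum_k\gamma_k\psi(k)=\psi(m)\psi(n).
\end{equation}

\subsubsection{Quaternionic Notation}

Let $\B$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and fix a maximal order $\cO$. For fractional right $\cO$-ideals $I,I'$ we put
$$ \Lambda(I,I'):=I\,I'^{-1}, \qquad Q(u):=\nrd(u)\nrd(I')/\nrd(I). $$
The form $Q$ is integral and primitive on $\Lambda(I,I')$, and the bilinear form $Q(u+v)-Q(u)-Q(v)$ has determinant $p^2$. We always measure lengths by
$$ |u|^2:=Q(u)/\sqrt{p}, $$
so that $\Lambda(I,I')$ has covolume $1/4$.

The Deuring correspondence is a bijection $x\mapsto [I_x]$ from $\cX$ to the set of right ideal classes. The lattice $\Lambda_{x,x'}:=\Lambda(I_x,I_{x'})$ with its form $Q$ is isometric to $\Hom(E_{x'},E_x)$ with the degree form. Its left and right orders are the maximal orders $\cO_x\simeq\End(E_x)$ and $\cO_{x'}$. We have $\cO_x\simeq\cO_y$ if and only if $y\in\{x,\bar{x}\}$.

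\subsubsection{Probabilistic Notation}

Let $\lambda(\ell)\in[-2,2]$ be independent random variables, where $\sqrt{\ell}\,\lambda(\ell)$ is distributed according to the spectral measure of the $(\ell+1)$-regular tree. We write $\E$ for the expectation and $\|\cdot\|_q$ for the norms on this probability space. Define $\lambda(m)$ by the Hecke relations and $\omega(m)$ by \eqref{eq: OmegaDef}. Then the variables
$$ \be_m:=\psi(m)^{1/2}\omega(m), \qquad m\geq 1, $$
are orthonormal (see \cite[\S 2.3]{Se97}). The bound $|\lambda(\ell^j)|\leq j+1$ gives
\begin{equation} \label{eq: OmegaBd}
|\omega(m)|\leq\tau(m)m^{-1/2}, \qquad |\be_{\ell^j}|\leq 2(j+1).
\end{equation}
The first bound also holds for $\omega_f(m)$, because $|\lambda_f(\ell)|\leq 2$.

A \emph{polynomial of height at most $X$} is a linear combination of the monomials $\prod_{\ell}\lambda(\ell)^{j_{\ell}}$ with $\prod_{\ell}\ell^{j_{\ell}}\leq X$, or equivalently of the $\be_m$ with $m\leq X$. Heights are submultiplicative. For such a polynomial $G$ with $X<p$ we write $G(f)$ for its value at $\lambda(\ell)=\lambda_f(\ell)$. For functions of $(f,g,h)$ we use three independent copies of the model.

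\subsection{Ramanujan Bounds}

For $p\nmid m$ let $\cX_m$ be the set of pairs $(x,C)$ with $C\subset E_x$ cyclic of order $m$, each pair having mass $1/w_x$. Functions on $\cX_m$ are required to depend only on the isomorphism class of $(E_x,C)$. For square-free $n$ prime to $pm$ put
$$ T_nG(x,C):=\sum_{D\subset E_x,\ |D|=n}G\big(E_x/D,(C+D)/D\big). $$

For an orthogonal representation $\cW$ of $\B_{\R}^{\times}/\R^{\times}\simeq\mathrm{SO}(3)$, let $\cA(\cW)$ be the space of $\cW$-valued functions $F$ on the right $\cO$-ideals such that $F(bI)=b\,F(I)$ for $b\in\B^{\times}$. It carries the squared norm $\int_{\cX}|F(I_x)|^2\,\ud x$. For $\ell\neq p$ put $T_{\ell}F(I):=\sum_JF(J)$, the sum being over the $\ell+1$ right ideals $J\subset I$ with $\nrd(J)=\ell\nrd(I)$. These \emph{neighbours} of $I$ contain $\ell I$.

\begin{proposition} \label{prop: Ram}
For $\ell\nmid pm$, the operator $T_{\ell}$ is self-adjoint of norm at most $2\sqrt{\ell}$ on each of the following spaces:
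\begin{itemize}
\item[(1)] the functions of mean zero on $\cX_m$;
\item[(2)] the space $\cA(\cW)$, for $\cW$ irreducible and non-trivial.
\end{itemize}
\end{proposition}

\begin{proof}
Self-adjointness comes from the dual isogeny in (1), and from the symmetry of the neighbour relation up to scalars in (2). For the eigenvalues in (1) see \cite{Pi90} or \cite[Theorem 1.4]{CL23}. In (2), if $\dim\cW=2j+1$, the eigenvalues are the numbers $\sqrt{\ell}\,\lambda_g(\ell)$ for newforms $g$ of weight $2j+2$ and level $p$ \cite{Ei73, JL70}, and Deligne's bound \cite{De74} applies.
\end{proof}

\subsection{Traces and a Large Sieve Inequality}

Let $\cl(D)$ be the Hurwitz class number. Eichler's trace formula \cite[Proposition 1.9]{Gr87} states that
\begin{equation} \label{eq: Eichler}
\tr T_n=V\id_{n=\square}+\sum_{t^2<4n}\cl_p(4n-t^2),
\end{equation}
where $0\leq\cl_p(D)\leq\cl(D)$, and $\cl_p(D)=0$ if $-D$ is a non-zero square modulo $p$. We have $\cl(D)\ll D^{1/2+\epsilon}$, and the Kronecker--Hurwitz relation gives $\sum_{t^2<4n}\cl(4n-t^2)\ll\sum_{d\mid n}d\ll\psi(n)$.

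\begin{lemma} \label{lem: Trace}
Let $m,n$ be prime to $p$.
\begin{itemize}
\item[(1)] We have $\tr(C_mC_n)=V\psi(m)\id_{m=n}+O(\psi(m)\psi(n))$.
\item[(2)] If $4mn<p$, then $\tr(C_mC_nT_p)\ll p^{1/2+\epsilon}\psi(m)\psi(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The first term of \eqref{eq: Eichler} is exactly the contribution of the endomorphisms lying in $\Z$. A cyclic endomorphism of degree $k>1$ does not lie in $\Z$. Hence $0\leq\tr C_k-V\id_{k=1}\ll\psi(k)$, and we conclude by \eqref{eq: HeckeRel}.

\noindent (2) Let $4k<p$. If $0<t^2<4kp$, then $p\nmid t$ and $\cl_p(4kp-t^2)=0$. Thus
$$ 0\leq\tr(C_kT_p)\leq\tr T_{kp}\leq\cl(4kp)\ll p^{1/2+\epsilon}\psi(k), $$
and we conclude by \eqref{eq: HeckeRel} again.
\end{proof}

\begin{corollary} \label{cor: LS}
For every polynomial $G$ of height at most $\sqrt{p}$ and every complex sequence $(a_f)$ we have
$$ \sum_{f\in\cF}|G(f)|^2\ll p\,\E|G|^2, \qquad \sum_{m\leq\sqrt{p}}\psi(m)|\widehat{a}(m)|^2\ll p\sum_{f\in\cF}|a_f|^2. $$
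\end{corollary}

\begin{proof}
Write $G=\sum_{m\leq\sqrt{p}}\xi_m\be_m$. By \eqref{eq: Eigen} and Lemma \ref{lem: Trace} (1),
$$ \sum_f|G(f)|^2\leq\Big\|\sum_m\xi_m\psi(m)^{-\frac12}C_m\Big\|_{\HS}^2\ll V\sum_m|\xi_m|^2+\Big(\sum_m|\xi_m|\psi(m)^{\frac12}\Big)^2\ll p\sum_m|\xi_m|^2. $$
The second inequality is dual to the first.
\end{proof}

\section{Diagonal Matrix Coefficients}

For a real kernel $P$ put $P_f:=\langle P\phi_f,\phi_f\rangle$, so that
\begin{equation} \label{eq: Duality}
\Big|\iint P\,M_a\Big|=\Big|\sum_fa_fP_f\Big|\leq\sum_f|P_f|.
\end{equation}
The right hand side no longer involves $a$. We bound it in terms of
$$ \cQ_n(P):=\tr(C_nPC_nP^{t})=\int_{\cX^4}P(x,y)P(x',y')C_n(x,x')C_n(y,y')\,\ud x\,\ud y\,\ud x'\,\ud y'. $$
Let $\cN_K$ be the set of products of two distinct primes in $(K,2K]$.

\begin{proposition} \label{prop: Amp}
For $p^{1/4}\leq K\leq p^{1/3}$ we have
$$ \sum_{f\in\cF}|P_f|\ll p^{\epsilon}\bigg\{\frac{p\,\|P\|}{\sqrt{K}}+\Big(\frac{p}{K^4}\sum_{n\in\cN_K}|\cQ_n(P)|\Big)^{\frac12}\bigg\}. $$
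\end{proposition}

\begin{proof}
Let $\cP$ be the set of primes in $(K,2K]$, so that $|\cP|\gg Kp^{-\epsilon}$. Call $f$ \emph{bad} if $\sum_{\ell\in\cP}\lambda_f(\ell)^2<|\cP|/2$. The operator $\sum_{\ell\in\cP}\ell^{-1}C_{\ell^2}$ acts on $\phi_f$ by $\sum_{\ell\in\cP}(\lambda_f(\ell)^2-1-\ell^{-1})$, which is less than $-|\cP|/2$ for bad $f$. By Lemma \ref{lem: Trace} (1) the trace of its square is $O(p|\cP|+K^2|\cP|^2)$. The number of bad forms is therefore
$$ \ll p/|\cP|+K^2\ll p^{1+\epsilon}K^{-1/2}. $$
Since $|P_f|\leq\|P\|$, their contribution is admissible.

For the other forms consider $A:=\sum_{\ell\in\cP}\ell^{-1}C_{\ell}PC_{\ell}$. We have $\langle A\phi_f,\phi_f\rangle=P_f\sum_{\ell\in\cP}\lambda_f(\ell)^2$. Hence
$$ \frac{|\cP|^2}{4}\sum_{f\ \text{not bad}}P_f^2\leq\|A\|_{\HS}^2=\sum_{\ell\in\cP}\ell^{-2}\|C_{\ell}PC_{\ell}\|_{\HS}^2+2\sum_{n\in\cN_K}n^{-1}\cQ_n(P). $$
The operator $C_{\ell}$ is the sum of an operator of rank one and norm $\ell+1$, and of an operator of norm at most $2\sqrt{\ell}$. So $\|C_{\ell}PC_{\ell}\|_{\HS}\ll(\ell^2+\ell\sqrt{p})\|P\|\ll\ell\sqrt{p}\,\|P\|$. It follows that
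$$ \sum_{f\ \text{not bad}}P_f^2\ll p^{\epsilon}\Big\{\frac{p\,\|P\|^2}{K}+\frac{1}{K^4}\sum_{n\in\cN_K}|\cQ_n(P)|\Big\}, $$
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Analysis at Close Pairs}

This section contains the proof of Theorem \ref{thm: Close}. We fix $m\leq m_0$ and take $K:=p^{1/3}$, so that $m$ is prime to every $n\in\cN_K$.

\subsection{Choice of Test Kernel}

We regard $M_a$ as the function $(x,C)\mapsto M_a(x,E_x/C)$ on $\cX_m$. Up to sign there are $w_y$ isogenies $E_x\to E_y$ with a given kernel $C$ such that $E_x/C\simeq E_y$. Hence $\int_{\cX_m}F=\iint C_mF$ for every kernel $F$. In particular $\cX_m$ has mass $V\psi(m)$, and by \eqref{eq: Eigen} the mean of $M_a$ on $\cX_m$ is $V^{-1}\widehat{a}(m)$.

Let $G$ be the function $\sgn(M_a-V^{-1}\widehat{a}(m))$ on $\cX_m$ minus its mean. Thus $|G|\leq 2$. Put
$$ P(x,y):=\sum_{\pm\varphi}G(x,\ker\varphi), $$
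where $\varphi:E_x\to E_y$ runs through the cyclic isogenies of degree $m$ up to sign. Then
\begin{equation} \label{eq: CloseDual}
\iint C_m\,\big|M_a-V^{-1}\widehat{a}(m)\big|=\int_{\cX_m}G\,M_a=\iint P\,M_a.
\end{equation}
Since $|P|\leq 2C_m$ pointwise, we have $\|P\|\leq 2\psi(m)$.

\subsection{Squares of Isogenies}

\begin{lemma} \label{lem: Squares}
For $n\in\cN_K$ we have $\cQ_n(P)\ll p\,\psi(m)\sqrt{n}+\psi(m)^2n^2$.
\end{lemma}

\begin{proof}
The quantity $\cQ_n(P)$ is the sum of
$$ (w_xw_yw_{x'}w_{y'})^{-1}\,G(x,\ker\varphi)\,G(x',\ker\varphi') $$
over the \emph{squares} formed by cyclic isogenies $\varphi:E_x\to E_y$ and $\varphi':E_{x'}\to E_{y'}$ of degree $m$, and isogenies $\alpha:E_x\to E_{x'}$ and $\beta:E_y\to E_{y'}$ of degree $n$, all taken up to sign. Call a square commutative if $\beta\varphi=\pm\varphi'\alpha$.

Fix $x$, $C=\ker\varphi$ and $D=\ker\alpha$. In a commutative square $\ker\varphi'=\alpha(C)$, because $(m,n)=1$. So there are $w_y$, $w_{x'}$ and $w_{y'}$ choices for $\varphi$, $\alpha$ and $\varphi'$, and then exactly one for $\beta$. The commutative squares therefore contribute $\int_{\cX_m}G\cdot T_nG$. This is $O(\sqrt{n}\,V\psi(m))$ by Proposition \ref{prop: Ram} (1).

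The same count shows that the commutative squares have total weight $V\psi(mn)$. All squares together have weight $\tr(C_{mn}^2)=V\psi(mn)+O(\psi(mn)^2)$ by Lemma \ref{lem: Trace} (1). Hence the other squares contribute $O(\psi(mn)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Close}]
By \eqref{eq: Duality}, Proposition \ref{prop: Amp} and Lemma \ref{lem: Squares}, the quantity \eqref{eq: CloseDual} is
$$ \ll p^{\epsilon}\psi(m)\big(pK^{-1/2}+p^{1/2}K\big)\ll m\,p^{5/6+\epsilon}. $$
\end{proof}

\section{Analysis at Distant Pairs}

This section contains the proof of Theorem \ref{thm: Distant}.

\subsection{Scarcity of Short Relations}

Let $\Lambda=\Lambda(I,I')$. We abbreviate $u^2:=u\otimes u$, and let $\Sym^2\Lambda$ be the lattice of rank $10$ spanned by the $u^2$ with $u\in\Lambda$. With the metric induced from $\Lambda$ we have $|u^2|=|u|^2$. The lattice $\Sym^2\Z^4$ has covolume $8$, so $\Sym^2\Lambda$ has covolume $8\cdot(1/4)^5=2^{-7}$. The form $Q$ defines a linear map $Q:\Sym^2\Lambda\to\Z$ by $Q(u^2):=Q(u)$. This map is onto because $Q$ is primitive. It is $\sqrt{p}$ times the trace, so it has norm $2\sqrt{p}$. Hence
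\begin{equation} \label{eq: Covol}
\text{the kernel of $Q$ in $\Sym^2\Lambda$ has rank $9$ and covolume $2^{-6}\sqrt{p}$.}
\end{equation}

\begin{definition}
A \emph{relation} of $\Lambda$ is a non-zero $T\in\Sym^2\Lambda$ with $Q(T)=0$.
\end{definition}

By \eqref{eq: Covol} no lattice has nine independent short relations. We now show that few lattices have even one. Otherwise some lattice would inherit nine of them from its neighbours.

\begin{proposition} \label{prop: Generic}
Let $Z\geq 1$. The number of $(x,x')\in\cX^2$ such that $\Lambda_{x,x'}$ has a relation of length at most $Z$ is $O(Z^{1/2}p^{2-1/36})$.
\end{proposition}

\begin{proof}
Let $\cW\subset\Sym^2\B_{\R}$ be the nine dimensional space of tensors killed by $\nrd$. The group $\B_{\R}^{\times}\times\B_{\R}^{\times}$ acts on $\B_{\R}$ through $\mathrm{SO}(4)$ by $u\mapsto(\nrd b'/\nrd b)^{1/2}\,bub'^{-1}$. The induced action on $\cW$ factors through $\mathrm{SO}(3)\times\mathrm{SO}(3)$ and is absolutely irreducible.

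Let $\Pi(I,I')\in\End(\cW)$ be the orthogonal projection onto the real span of the relations of $\Lambda(I,I')$ of length at most $Z$. For $b,b'\in\B^{\times}$ the map $u\mapsto bub'^{-1}$ is an isometry from $\Lambda(I,I')$ to $\Lambda(bI,b'I')$. So $\Pi$ is equivariant for the action on $\End(\cW)$ by conjugation. Put
$$ \beta:=V^{-2}\iint\tr\Pi(I_x,I_{x'})\,\ud x\,\ud x'=V^{-2}\iint\|\Pi(I_x,I_{x'})\|_{\HS}^2\,\ud x\,\ud x'\leq 9. $$
The number to be estimated is at most $9V^2\beta$. We may assume $\beta>0$. Choose a prime $\ell\neq p$ with $324/\beta<\ell\ll 1/\beta$, and put
$$ \Pi_{\ell}(I,I'):=(\ell+1)^{-2}\sum_{J,J'}\Pi(J,J'), $$
where $J$ and $J'$ run through the neighbours of $I$ and $I'$.

The representation $\End(\cW)$ is an orthogonal sum of products $\cW_1\otimes\cW_2$ of irreducible representations of $\mathrm{SO}(3)$. Accordingly the space of equivariant functions is the orthogonal sum of the spaces $\cA(\cW_1)\otimes\cA(\cW_2)$, on which the above averaging acts as $(\ell+1)^{-2}T_{\ell}\otimes T_{\ell}$. The only invariant vectors of $\End(\cW)$ are the scalars. By Proposition \ref{prop: Ram}, the averaging thus has norm at most $2/\sqrt{\ell}$ on the orthogonal complement of the constant scalar functions. The projection of $\Pi$ onto those functions is $(\beta/9)\mathrm{Id}$. Hence
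$$ V^{-2}\iint\big\|\Pi_{\ell}(I_x,I_{x'})-\tfrac{\beta}{9}\mathrm{Id}\big\|_{\HS}^2\,\ud x\,\ud x'\leq\frac{4\beta}{\ell}<\Big(\frac{\beta}{9}\Big)^2. $$
So $\Pi_{\ell}(I,I')$ is invertible for some $(I,I')$. For this pair, the relations of length at most $Z$ of the lattices $\Lambda(J,J')$ together span $\cW$.

From $J\subset I$ and $\ell I'\subset J'$ we get $\ell\Lambda(J,J')\subset\Lambda(I,I')$, and the two lattices carry the same form $Q$. If $T$ is a relation of $\Lambda(J,J')$, then $\ell^2T$ is therefore a relation of $\Lambda(I,I')$. Thus $\Lambda(I,I')$ has nine independent relations of length at most $\ell^2Z$. Hadamard's inequality and \eqref{eq: Covol} give $(\ell^2Z)^9\gg\sqrt{p}$. We conclude that $\beta\ll 1/\ell\ll Z^{1/2}p^{-1/36}$.
\end{proof}

\subsection{Rigidity of Isogeny Lattices}

In this subsection $\Lambda=\Lambda_{x,x'}$ and $\Lambda'=\Lambda_{y,y'}$, with forms $Q$ and $Q'$.

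\begin{lemma} \label{lem: Rigid}
Let $H\geq 1$, and assume that $\Lambda'$ has no relation of length at most $2^{33}H^{22}$. Let $\cU\subset\Lambda$ be a set of vectors of length at most $2H$ such that:
\begin{itemize}
\item[(1)] the $Q(u)$, $u\in\cU$, are distinct square-free positive integers represented by $Q'$ on $\Lambda'$;
\item[(2)] no non-zero rational quartic form vanishes on $\cU$.
\end{itemize}
Then there are an isometry $A:(\B,Q)\to(\B,Q')$ and a positive integer $k\leq 64H^4$ with $kA\Lambda\subset\Lambda'$ and $k\Lambda'\subset A\Lambda$.
\end{lemma}

\begin{proof}
For $u\in\cU$ choose $v(u)\in\Lambda'$ with $Q'(v(u))=Q(u)$. By (2) no non-zero linear or quadratic form vanishes on $\cU$ either. So there are $u_1,\dots,u_{10}\in\cU$ such that the $u_i^2$ form a basis of $\Sym^2\B$. Define a linear map $\Phi$ on $\Sym^2\B$ by $\Phi(u_i^2):=v(u_i)^2$.

We first show that
\begin{equation} \label{eq: Linear}
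\Phi(u^2)=v(u)^2 \qquad \text{for all } u\in\cU.
\end{equation}
Cramer's rule in a basis of $\Sym^2\Lambda$ gives $t_0u^2=\sum_it_iu_i^2$ with integers $t_i$ and $t_0\neq 0$. Hadamard's inequality gives $|t_i|\leq 2^7(4H^2)^{10}$ for $0\leq i\leq 10$. The tensor $T:=t_0v(u)^2-\sum_it_iv(u_i)^2\in\Sym^2\Lambda'$ satisfies
$$ Q'(T)=t_0Q(u)-\sum_it_iQ(u_i)=0, \qquad |T|\leq 11\cdot 2^7(4H^2)^{11}\leq 2^{33}H^{22}. $$
Hence $T=0$, which is \eqref{eq: Linear}.

Next let $(q_{ij}(u))$ be the symmetric matrix of $\Phi(u^2)$ in a basis of $\Lambda'$, so that the $q_{ij}$ are rational quadratic forms in $u\in\B$. As $v(u)\neq 0$, we may assume $q_{11}\neq 0$. By \eqref{eq: Linear} the identities
$$ q_{11}q_{ij}=q_{1i}q_{1j} $$
hold on $\cU$, hence identically by (2). In particular $q_{11}$ divides $q_{1j}^2$.

Suppose that $q_{11}$ has no repeated factor. Then every $q_{1j}$, and so every $q_{ij}$, is a constant multiple of $q_{11}$. All the $v(u)$ are then proportional, and the $Q(u)$ lie in one square class. This contradicts (1). Therefore $q_{11}=c\,l_1^2$ with $c\in\Q^{\times}$ and a rational linear form $l_1$. It follows that $q_{1j}=c\,l_1l_j$ and $q_{ij}=c\,l_il_j$ for rational linear forms $l_j$. Evaluating a non-zero diagonal entry at a point of $\cU$ shows that $c$ is a square, so we may take $c=1$. The $l_j$ are then the coordinates of a linear map $A$ with $v(u)=\pm Au$ for all $u\in\cU$.

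The quadratic form $Q'(Au)-Q(u)$ vanishes on $\cU$, so $A$ is an isometry. Four independent vectors of $\cU$ span a sublattice $\Lambda_0\subset\Lambda$ of index $k\leq 4(2H)^4$. Its image $A\Lambda_0$ lies in $\Lambda'$, with the same index because $\Lambda$ and $\Lambda'$ have the same covolume. Thus $kA\Lambda\subset A\Lambda_0\subset\Lambda'$ and $k\Lambda'\subset A\Lambda_0\subset A\Lambda$.
\end{proof}

\begin{lemma} \label{lem: Orders}
If the conclusion of Lemma \ref{lem: Rigid} holds and $k^4\leq m_0$, then $(x,y)$ or $(x',y)$ is close.
\end{lemma}

\begin{proof}
The map $A$ is a similitude of $(\B,\nrd)$. So it has the form $u\mapsto bub'$ or $u\mapsto b\bar{u}b'$ with $b,b'\in\B^{\times}$ (see \cite[\S 4.5]{Vo21}). The left order $\cO'$ of $A\Lambda$ is therefore conjugate to $\cO_x$ or to $\cO_{x'}$. From $k^2\cO'\Lambda'\subset k\cO'A\Lambda=kA\Lambda\subset\Lambda'$ we get $k^2\cO'\subset\cO_y$.

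The right $\cO$-ideal $J:=k^2\cO'I_y$ has left order $\cO'$, so its class corresponds to one of $x,\bar{x},x',\bar{x}'$. It satisfies $k^2I_y\subset J\subset I_y$. Hence $1\in\Lambda(I_y,J)$, and this element is an isogeny of degree $\nrd(J)/\nrd(I_y)\leq k^4$. Applying Frobenius if necessary, we obtain the claim.
\end{proof}

\subsection{Bound along a Matching}

\begin{proposition} \label{prop: Matching}
Let $\cX'\subset\cX$, and let $\pi:\cX'\to\cX$ be an injective map such that $(x,\pi(x))$ is distant for every $x\in\cX'$. Then
$$ \sum_{x\in\cX'}|M_a(x,\pi(x))|\ll p^{1-\frac{1}{936}+\epsilon}. $$
\end{proposition}

\begin{proof}
Take
$$ H:=p^{1/468}, \qquad K:=p^{1/4}H. $$
Let $P(x,y):=\sgn M_a(x,y)$ if $x\in\cX'$ and $y=\pi(x)$, and $P(x,y):=0$ otherwise. Then $\|P\|\leq 1$. By \eqref{eq: Duality} and Proposition \ref{prop: Amp} it suffices to prove
\begin{equation} \label{eq: Goal}
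\sum_{n\in\cN_K}\ \sum_{x,x'\in\cX'}C_n(x,x')\,C_n(\pi(x),\pi(x'))\ll\frac{pK^4}{H}.
\end{equation}

\noindent \emph{Multiple isogenies.} For integers $r,r'\geq 0$ we have $rr'\leq\id_{r>0}\id_{r'>0}+r(r-1)+r'(r'-1)$. Lemma \ref{lem: Trace} (1) gives
$$ \iint C_n(x,x')\big(C_n(x,x')-1\big)\,\ud x\,\ud x'=\tr(C_n^2)-V\psi(n)\ll n^2. $$
Let $N(x,x')$ be the number of $n\in\cN_K$ represented by both $\Lambda_{x,x'}$ and $\Lambda_{\pi(x),\pi(x')}$. Since $\pi$ is injective, the left hand side of \eqref{eq: Goal} is at most $\sum_{x,x'\in\cX'}N(x,x')+O(K^6)$. The error term is admissible.

\noindent \emph{Exceptional pairs.} Call $(x,x')\in\cX'^2$ exceptional if $\Lambda_{\pi(x),\pi(x')}$ has a relation of length at most $2^{33}H^{22}$, or if $(x',\pi(x))$ is close. Each class is close to $O(m_0^2)$ classes. By Proposition \ref{prop: Generic} and the injectivity of $\pi$, the number of exceptional pairs is
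$$ \ll H^{11}p^{2-1/36}+p\,m_0^2\ll p^2H^{-2}. $$
By Lemma \ref{lem: Trace} (1) we have
$$ \sum_{x,x'\in\cX'}N(x,x')^2\ll\sum_{n,n'\in\cN_K}\tr(C_nC_{n'})\ll pK^4+K^8\ll K^8. $$
By the Cauchy--Schwarz inequality the exceptional pairs contribute $O(pK^4/H)$.

\noindent \emph{Remaining pairs.} Let $(x,x')$ be not exceptional. For each $n$ counted by $N(x,x')$ choose $u\in\Lambda_{x,x'}$ with $Q(u)=n$, and let $\cU$ be the set of these vectors. They have length at most $2H$, because $n\leq 4K^2=4H^2\sqrt{p}$. Note that $(64H^4)^4\ll p^{4/117}$ is less than $m_0$ for large $p$. If no non-zero quartic form vanished on $\cU$, Lemmas \ref{lem: Rigid} and \ref{lem: Orders} would show that $(x,\pi(x))$ or $(x',\pi(x))$ is close. Both are excluded. Hence $\cU$ lies on a quartic hypersurface.

Let $\varrho(x,x')\ll 1$ be the length of a shortest non-zero vector of $\Lambda_{x,x'}$. In a Minkowski reduced basis the vectors of $\cU$ have coordinates $O(H/\varrho(x,x'))$. A non-zero quartic form in four variables has $O(X^3)$ integral zeros in $[-X,X]^4$ for $X\geq 1$. Therefore $N(x,x')\ll H^3\varrho(x,x')^{-3}$. A shortest vector is a cyclic isogeny of degree $n=\varrho(x,x')^2\sqrt{p}\ll\sqrt{p}$, so
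$$ \sum_{x,x'\in\cX}\varrho(x,x')^{-3}\leq p^{3/4}\sum_{n\ll\sqrt{p}}n^{-3/2}\sum_{x,x'\in\cX}C_n(x,x')\ll p^{7/4}\sum_{n\ll\sqrt{p}}\frac{\psi(n)}{n^{3/2}}\ll p^2. $$
The remaining pairs thus contribute $O(p^2H^3)=O(pK^4/H)$. This proves \eqref{eq: Goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Distant}]
The pairs with $|M_a(x,y)|\leq 1/p$ contribute $O(1/p)$. For $1/p\leq t\leq 3$, consider the bipartite graph on two copies of $\cX$ whose edges are the distant pairs with $t<|M_a(x,y)|\leq 2t$. By \eqref{eq: Row} its degrees are at most $9t^{-2}$. By K\H{o}nig's edge colouring theorem it is a union of at most $9t^{-2}$ matchings. Proposition \ref{prop: Matching} bounds the sum of $|M_a|^3$ over its edges by
$$ (2t)^2\cdot 9t^{-2}\cdot O\big(p^{1-\frac{1}{936}+\epsilon}\big). $$
We conclude by summing over $O(\log p)$ dyadic values of $t$.
\end{proof}

\section{Trilinear Moment}

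\begin{proof}[Proof of Theorem \ref{thm: Tri}]
By trilinearity we may assume that $a,b,c$ are real. Put $\kappa:=1/936$. By \eqref{eq: Row} we have $\iint|M_aM_bM_c|\ll p$. Replacing $(p/12)^2$ by $V^2$ in \eqref{eq: Cubic} therefore costs $O(p^2)$. H\"older's inequality and Theorem \ref{thm: Distant} then give
\begin{equation} \label{eq: OnlyClose}
\sum_{f,g,h}a_fb_gc_h\cL(f,g,h)=V^2\iint_{\mathrm{close}}M_aM_bM_c+O(p^{3-\kappa+\epsilon}).
\end{equation}

Every isogeny of degree less than $p$ is an integer multiple of a cyclic one. So the close pairs form the support of the integer valued kernel
$$ \Delta(x,y):=\sum_{m\leq m_0}\big\{C_m(x,y)+C_m(x,\bar{y})\big\}. $$
We have $0\leq\Delta-\id_{\mathrm{close}}\leq\Delta(\Delta-1)$. By Lemma \ref{lem: Trace},
$$ \iint\Delta(\Delta-1)=2\sum_{m,m'\leq m_0}\tr\big(C_mC_{m'}(1+T_p)\big)-2V\sum_{m\leq m_0}\psi(m)\ll p^{1/2+\epsilon}m_0^4. $$
We may thus replace $\id_{\mathrm{close}}$ by $\Delta$ in \eqref{eq: OnlyClose}.

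The kernels $M_a,M_b,M_c$ and their means on $\cX_m$ are bounded by $3$. Three applications of Theorem \ref{thm: Close} give
$$ \iint C_m\,M_aM_bM_c=V^{-2}\psi(m)\,\widehat{a}(m)\widehat{b}(m)\widehat{c}(m)+O(m\,p^{5/6+\epsilon}). $$
By \eqref{eq: Eigen}, changing $y$ into $\bar{y}$ amounts to changing $a_f,b_g,c_h$ into $\eta_fa_f,\eta_gb_g,\eta_hc_h$. Since $m_0^2p^{5/6}=p^{19/21}$, we obtain
$$ \sum_{f,g,h}a_fb_gc_h\cL(f,g,h)=\sum_{f,g,h}a_fb_gc_h(1+\eta_f\eta_g\eta_h)\sum_{m\leq m_0}\nu(m)+O(p^{3-\kappa+\epsilon}). $$

It remains to replace $\id_{m\leq m_0}$ by $\theta(m)$. Their difference is bounded by $1$ and supported on $Y'<m\leq\sqrt{p}$, where $Y':=\min(Y,m_0)$. In this range $\widehat{c}(m)\ll p^{1+\epsilon}Y'^{-1/2}$ by \eqref{eq: OmegaBd}. The Cauchy--Schwarz inequality and Corollary \ref{cor: LS} give
$$ \sum_{Y'<m\leq\sqrt{p}}\psi(m)\big|\widehat{a}(m)\widehat{b}(m)\widehat{c}(m)\big|\ll p^{3+\epsilon}Y'^{-1/2}\ll p^{3+\epsilon}\big(p^{-\kappa}+Y^{-1/2}\big). $$
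The same bound holds for the weights twisted by $\eta$.
\end{proof}

\section{Proof of Central Result} \label{sec: Central}

Let $\cF_1,\cF_2,\cF_3$ be as in Theorem \ref{thm: NV}, and put $\mathcal{B}:=\cF_1\times\cF_2\times\cF_3$. We fix
$$ \kappa:=\tfrac{1}{936}, \qquad \delta:=\tfrac{1}{4000}, \qquad Y:=p^{2\kappa}, \qquad D:=p^{3\kappa/2}, \qquad z:=(\log p)^3. $$
Note that $\delta<\kappa/4$ and $|\cF_i|\geq p^{1-\delta}$. An integer is \emph{smooth} if all its prime factors are at most $z$, and \emph{rough} if they all exceed $z$.

\subsection{Choice of Mollifier}

Write $\lambda_f(\ell)=\alpha_f+\alpha_f^{-1}$ with $|\alpha_f|=1$, and similarly for $g$ and $h$. Define a multiplicative function $\nu^*$ by
$$ \sum_{j\geq 0}\nu^*(\ell^j)X^j:=\frac{(1-\ell^{-2}X^4)^2\prod_{\pm,\pm,\pm}\big(1-\alpha_f^{\pm1}\alpha_g^{\pm1}\alpha_h^{\pm1}\ell^{-1/2}X\big)}{\prod_{i=-1}^{1}(1-\alpha_f^{2i}\ell^{-1}X^2)(1-\alpha_g^{2i}\ell^{-1}X^2)(1-\alpha_h^{2i}\ell^{-1}X^2)}. $$
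It has the following properties.
\begin{itemize}
\item[(1)] We have $\sum_j\nu(\ell^j)\cdot\sum_j\nu^*(\ell^j)=1$, by \eqref{eq: Ichino}.
\item[(2)] Expanding the $19$ factors, we see that $\sqrt{m}\,\nu^*(m)$ is a sum of at most $\tau(m)^{19}$ functions of the form $a_fb_gc_h$ with $|a_f|=|b_g|=|c_h|=1$.
\item[(3)] The coefficient $\nu^*(\ell^j)$ has degree at most $j$ in $\alpha_f^{\pm1}$ and is invariant under $\alpha_f\mapsto\alpha_f^{-1}$, and likewise for $g$ and $h$. So $\nu^*(m)$, like $\nu(m)$, is a polynomial of height at most $m$ in each of $f,g,h$.
\end{itemize}

Fix a smooth function $\varpi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We introduce three functions of $(f,g,h)$:
$$ S^{\flat}:=\sum_{m\ \mathrm{smooth}}\nu(m)\varpi\Big(\frac{m}{Y}\Big), \qquad S^{\sharp}:=\sum_{\substack{m\ \mathrm{rough}\\ m\leq Y}}\nu(m), \qquad R:=\sum_{m\ \mathrm{smooth}}\nu^*(m)\varpi\Big(\frac{m}{D}\Big). $$
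By multiplicativity $S^{\flat}S^{\sharp}=\sum_m\theta(m)\nu(m)$, with a function $\theta$ allowed in Theorem \ref{thm: Tri}. By (2), the function $\id_{\mathcal{B}}R$ is a linear combination of product weights bounded by $1$, with coefficients whose absolute values sum to $O(D^{1/2+\epsilon})$. The root number is $+1$ on $\mathcal{B}$, so Theorem \ref{thm: Tri} gives
\begin{equation} \label{eq: Mollified}
\sum_{\mathcal{B}}\cL\,R=2\sum_{\mathcal{B}}S^{\flat}S^{\sharp}R+O\big(p^{3-\kappa/4+\epsilon}\big).
\end{equation}

\subsection{Contribution of Small Primes}

\begin{lemma} \label{lem: Small}
We have $\sum_{f,g,h\in\cF}|(S^{\flat}R-1)S^{\sharp}|\ll p^{3-\kappa/4+\epsilon}$.
\end{lemma}

\begin{proof}
Both $S^{\flat}R-1$ and $S^{\sharp}$ have height at most $\sqrt{p}$ in each variable. Applying Corollary \ref{cor: LS} in $f$, $g$ and $h$ in turn, we bound the sum by $O(p^3\|S^{\flat}R-1\|_2\|S^{\sharp}\|_2)$. By orthogonality $\|S^{\sharp}\|_2^2\leq\sum_{m\leq Y}\psi(m)^{-1}\ll\log p$.

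In the random model consider the finite Euler products
$$ I(s):=\sum_{m\ \mathrm{smooth}}\nu(m)m^{-s}, \qquad I^*(s):=\sum_{m\ \mathrm{smooth}}\nu^*(m)m^{-s}. $$
They converge absolutely for $\Re s>-1/2$, and $I(0)I^*(0)=1$ by (1). Let $\Re s\geq-1/6$. The factor of $I(s)$ at $\ell$ is $1+\nu(\ell)\ell^{-s}+O(\ell^{-2/3})$, where the middle term is $O(\ell^{-1/3})$ and has mean zero. The same holds for $I^*(s)$. By independence,
$$ \E|I(s)|^4+\E|I^*(s)|^4\ll\prod_{\ell\leq z}\big(1+O(\ell^{-2/3})\big)\ll\exp\big(O(z^{1/3}/\log z)\big)\ll p^{\epsilon}. $$

The Mellin transform $\widetilde{\varpi}(s)$ decays rapidly in vertical strips, and its only pole is a simple one at $s=0$ with residue $1$. Hence
$$ S^{\flat}-I(0)=\int_{(-1/6)}I(s)\widetilde{\varpi}(s)Y^s\frac{\ud s}{2\pi i}, \qquad R-I^*(0)=\int_{(-1/6)}I^*(s)\widetilde{\varpi}(s)D^s\frac{\ud s}{2\pi i}. $$
By Minkowski's inequality both differences have $\|\cdot\|_4$-norm $O(p^{\epsilon}D^{-1/6})$. Now
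$$ S^{\flat}R-1=(S^{\flat}-I(0))R+I(0)(R-I^*(0)), $$
so H\"older's inequality gives $\|S^{\flat}R-1\|_2\ll p^{\epsilon}D^{-1/6}=p^{-\kappa/4+\epsilon}$.
\end{proof}

\subsection{Contribution of Large Primes}

Let $\Omega(m)$ be the number of prime factors of $m$, counted with multiplicity.

\begin{lemma} \label{lem: Hyper}
Let $q\geq 2$, and let $G$ be a finite real linear combination of the $\be_m$ with $\Omega(m)\leq d$. Then $\|G\|_q^2\leq(100q)^d\|G\|_2^2$.
\end{lemma}

\begin{proof}
Put $\rho:=(100q)^{-1/2}$. It suffices to show that the operator $\be_m\mapsto\rho^{\Omega(m)}\be_m$ has norm at most $1$ from $\mathrm{L}^2$ to $\mathrm{L}^q$. By Minkowski's inequality this property passes to tensor products, so we consider a single prime $\ell$.

For real $\xi_j$ put $F:=\sum_{j\geq 1}\rho^j\xi_j\be_{\ell^j}$. Then $\E F=0$. By \eqref{eq: OmegaBd} we have $|F|\leq r$, where $r^2:=q^{-1}\sum_{j\geq 1}\xi_j^2$. Convexity and Bonami's two-point inequality \cite{Bo70} give
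$$ \E|\xi_0+F|^q\leq\tfrac12\big(|\xi_0+r|^q+|\xi_0-r|^q\big)\leq\big(\xi_0^2+(q-1)r^2\big)^{q/2}\leq\Big(\sum_{j\geq 0}\xi_j^2\Big)^{q/2}. $$
\end{proof}

\begin{lemma} \label{lem: Large}
We have $\sum_{\mathcal{B}}S^{\sharp}=|\mathcal{B}|\,(1+O(z^{-1/7}))$.
\end{lemma}

\begin{proof}
Let $\omega_i(m)$ be the mean of $\omega_f(m)$ over $f\in\cF_i$. Then
\begin{equation} \label{eq: RoughMean}
\frac{1}{|\mathcal{B}|}\sum_{\mathcal{B}}S^{\sharp}=1+\sum_{\substack{m\ \mathrm{rough}\\ z<m\leq Y}}\psi(m)\omega_1(m)\omega_2(m)\omega_3(m).
\end{equation}
Let $z\leq X\leq 2Y$, and let $k$ be the largest integer with $X^k\leq\sqrt{p}$. Then $k\geq\log p/(4\log X)$. For large $p$ we also have $200k\leq\log p=z^{1/3}$.

Let $G$ be a real linear combination of the $\be_m$ with $m\leq X$ rough, normalized by $\|G\|_2=1$. These $m$ satisfy $\Omega(m)\leq\log X/\log z$, so Lemma \ref{lem: Hyper} gives $\|G\|_{2k}^2\leq X^{1/3}$. The polynomial $G^k$ has height at most $\sqrt{p}$. By H\"older's inequality and Corollary \ref{cor: LS},
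$$ \Big|\frac{1}{|\cF_i|}\sum_{f\in\cF_i}G(f)\Big|^2\leq\Big(\frac{1}{|\cF_i|}\sum_{f\in\cF}G(f)^{2k}\Big)^{\frac1k}\ll p^{\delta/k}\|G\|_{2k}^2\leq X^{\frac13+4\delta}. $$
Taking the supremum over $G$ we obtain
$$ \sum_{\substack{m\ \mathrm{rough}\\ m\leq X}}\psi(m)\omega_i(m)^2\ll X^{\frac13+4\delta}. $$
We use this for $i=1,2$, and bound $\omega_3(m)$ by \eqref{eq: OmegaBd}. The terms of \eqref{eq: RoughMean} with $X/2<m\leq X$ then contribute $O(X^{-1/6+4\delta+\epsilon})=O(X^{-1/7})$. Summing over dyadic $X\geq z$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: NV}]
By \eqref{eq: Mollified} and Lemmas \ref{lem: Small} and \ref{lem: Large},
$$ \sum_{(f,g,h)\in\mathcal{B}}\cL(f,g,h)R(f,g,h)=2|\mathcal{B}|\big(1+O(z^{-1/7})\big)+O\big(p^{3-\frac{1}{3744}+\epsilon}\big). $$
Since $|\mathcal{B}|\geq p^{3-1/4000}$, the right hand side is non-zero for large $p$. Hence $\cL(f,g,h)\neq 0$ for some $(f,g,h)\in\mathcal{B}$.
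\end{proof}

\begin{thebibliography}{99}

\bibitem{AL15} \textsc{Anantharaman, N., and Le Masson, E.} Quantum ergodicity on large regular graphs. \emph{Duke Math. J. 164} (2015), 723--765.

\bibitem{BS96} \textsc{B\"ocherer, S., and Schulze-Pillot, R.} On the central critical value of the triple product $L$-function. In \emph{Number Theory (Paris, 1993--1994)}, London Math. Soc. Lecture Note Ser. 235, Cambridge University Press, 1996, 1--46.

\bibitem{Bo70} \textsc{Bonami, A.} \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann. Inst. Fourier 20} (1970), 335--402.

\bibitem{BLL16} \textsc{Brooks, S., Le Masson, E., and Lindenstrauss, E.} Quantum ergodicity and averaging operators on the sphere. \emph{Int. Math. Res. Not.} (2016), 6034--6064.

\bibitem{CL23} \textsc{Codogni, G., and Lido, G.} Spectral theory of isogeny graphs. arXiv:2308.13913.

\bibitem{De74} \textsc{Deligne, P.} La conjecture de Weil. I. \emph{Publ. Math. IH\'ES 43} (1974), 273--307.

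\bibitem{Ei73} \textsc{Eichler, M.} The basis problem for modular forms and the traces of the Hecke operators. In \emph{Modular Functions of One Variable I}, Lecture Notes in Math. 320, Springer, 1973, 75--151.

\bibitem{EMV09} \textsc{Einsiedler, M., Margulis, G., and Venkatesh, A.} Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces. \emph{Invent. Math. 177} (2009), 137--212.

\bibitem{FW10} \textsc{Feigon, B., and Whitehouse, D.} Exact averages of central values of triple product $L$-functions. \emph{Int. J. Number Theory 6} (2010), 1609--1624.

\bibitem{Go08} \textsc{Gowers, W. T.} Quasirandom groups. \emph{Combin. Probab. Comput. 17} (2008), 363--387.

\bibitem{Gr87} \textsc{Gross, B. H.} Heights and the special values of $L$-series. In \emph{Number Theory (Montreal, 1985)}, CMS Conf. Proc. 7, Amer. Math. Soc., 1987, 115--187.

\bibitem{GK92} \textsc{Gross, B. H., and Kudla, S. S.} Heights and the central critical values of triple product $L$-functions. \emph{Compositio Math. 81} (1992), 143--209.

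\bibitem{Gu21} \textsc{Guan, B.} Averages and nonvanishing of central values of triple product $L$-functions. Preprint, 2021.

\bibitem{HK91} \textsc{Harris, M., and Kudla, S. S.} The central critical value of a triple product $L$-function. \emph{Ann. of Math. 133} (1991), 605--672.

\bibitem{Ic08} \textsc{Ichino, A.} Trilinear forms and the central values of triple product $L$-functions. \emph{Duke Math. J. 145} (2008), 281--307.

\bibitem{IS95} \textsc{Iwaniec, H., and Sarnak, P.} $L^{\infty}$ norms of eigenfunctions of arithmetic surfaces. \emph{Ann. of Math. 141} (1995), 301--320.

\bibitem{JL70} \textsc{Jacquet, H., and Langlands, R. P.} \emph{Automorphic Forms on $\mathrm{GL}(2)$}. Lecture Notes in Math. 114, Springer, 1970.

\bibitem{KKL88} \textsc{Kahn, J., Kalai, G., and Linial, N.} The influence of variables on Boolean functions. In \emph{29th Annual Symposium on Foundations of Computer Science}, 1988, 68--80.

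\bibitem{Ma23} \textsc{Mayo, S.} Automorphisms of the supersingular isogeny graph. arXiv:2305.08158.

\bibitem{Pi90} \textsc{Pizer, A. K.} Ramanujan graphs and Hecke operators. \emph{Bull. Amer. Math. Soc. 23} (1990), 127--137.

\bibitem{RS15} \textsc{Radziwi{\l}{\l}, M., and Soundararajan, K.} Moments and distribution of central $L$-values of quadratic twists of elliptic curves. \emph{Invent. Math. 202} (2015), 1029--1068.

\bibitem{Se97} \textsc{Serre, J.-P.} R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$. \emph{J. Amer. Math. Soc. 10} (1997), 75--102.

\bibitem{Vo21} \textsc{Voight, J.} \emph{Quaternion Algebras}. Graduate Texts in Math. 288, Springer, 2021.

\bibitem{Wo78} \textsc{Wolpert, S.} The eigenvalue spectrum as moduli for flat tori. \emph{Trans. Amer. Math. Soc. 244} (1978), 313--321.

\end{thebibliography}

\end{document}
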